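\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\w}{\omega}
\newcommand{\W}{\Omega}
\newcommand{\sm}{\setminus}
\newcommand{\mm}{\mathbf m}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title{Hard Disks on a Fine Lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the hard-core gas on $\Z^2$ with a large exclusion distance $D$. We show that all its Gibbs measures are translation invariant up to fugacity $\exp(D^\gamma)$, for a universal $\gamma>0$, so that crystalline order can only occur at densities which tend to close packing. More generally, hard disks do not lock into a periodic substrate of any strength when its mesh is fine enough.
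\end{abstract}

\maketitle

\section{Introduction}

This paper addresses the question of whether the crystals formed by hard particles on a planar lattice survive when the lattice is refined. The standard model is the hard-core lattice gas, a random set $\w\subset\Z^2$ with formal weight
\begin{equation}\label{e:model}
\lambda^{\#\w}\prod_{\{x,y\}\subset\w}\one\{|x-y|\geq D\}.
\end{equation}
For the Euclidean norm these are lattice hard disks, also known as the $k$-NN model. For the maximum norm they are $D\times D$ hard squares. The first proof of crystalline order, for nearest neighbor exclusion, is due to R. Dobrushin \cite{Do}. A. Mazel, I. Stuhl and Y. Suhov \cite{MSS1} proved that disks crystallize at large fugacity $\lambda$ for all but finitely many attainable values of $D$. See also \cite{MSS2,HJ} for other lattices and shapes, and \cite{HP} for the columnar order of $2\times2$ squares.

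As $D\to\infty$ with $\lambda D^2$ fixed, \eqref{e:model} formally converges to the hard disk model in the plane. There the situation is the opposite one. After the work of N. Mermin \cite{Me} and of J. Fr\"ohlich and C. Pfister \cite{FP} on smooth interactions, T. Richthammer \cite{R1} established the following.

\begin{proposition}\label{p:richthammer}
At every activity, all Gibbs measures of the hard disk model in $\R^2$ are translation invariant.
\end{proposition}

This says nothing about a fixed $D$, however large. The proof displaces the particles by slowly varying real amounts, which is not possible on a lattice. What the lattice gas does for large $D$ is the problem discussed by T. Nath and R. Rajesh in \cite{NR}, where it is noted that simulations such as those of \cite{FAL} only reach small values of $D$. The theory of melting of D. Nelson and B. Halperin \cite{NH} predicts that a two dimensional solid floats over a sufficiently fine substrate, without long range positional order. To our knowledge, translation invariance for \eqref{e:model} with large $D$ was only known in the dilute regime $\lambda=O(D^{-2})$, where the Gibbs measure is unique \cite{We}.

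In this paper we prove that Proposition \ref{p:richthammer} persists on the lattice at every density below close packing. Let $\rho_*$ be the largest density of a subset of $\R^2$ with mutual distances at least one.

\begin{theorem}\label{t:lattice}
There is a universal $\gamma>0$ such that, for any norm on $\R^2$ and all sufficiently large $D$, the following hold.
\begin{enumerate}
\item If $\lambda\leq\exp(D^\gamma)$, then every Gibbs measure of \eqref{e:model} is invariant under all the translations of $\Z^2$.
\item Under a Gibbs measure which is not translation invariant, the lower density of $\w$ is almost surely at least $(1-D^{-\gamma/2})\rho_*D^{-2}$.
\end{enumerate}
\end{theorem}

Continuum disks are observed to freeze at a packing fraction near $0.72$ \cite{BK}, well below the maximal value $\pi/\sqrt{12}$. By Theorem \ref{t:lattice}, the onset of sublattice order does not converge to that transition.

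The lattice is a particular case of a substrate. Let $\Gamma\subset\R^2$ be a lattice with \emph{mesh} $\e=\max_x\dist(x,\Gamma)$, and let $\sigma\neq0$ be a locally finite $\Gamma$-periodic measure with \emph{mean activity} $z=\lim_{r\to\infty}r^{-2}\sigma(B_r)$. For instance $\sigma=e^{-V}dx$ for a periodic potential $V$, or $\sigma$ is a multiple of the counting measure of a honeycomb. A Gibbs measure is the law of a random set with mutual distances at least one, with the following property. Given its points outside of a bounded Borel set $\Lambda$, the points in $\Lambda$ form a Poisson process of intensity $\sigma|_\Lambda$ conditioned on all distances being at least one. In particular multiple points are excluded.

\begin{theorem}\label{t:main}
There are universal $\alpha,\e_0>0$ such that, for any norm, if $\e\leq\e_0$ and $z\leq\exp(\e^{-\alpha})$ then every Gibbs measure is $\Gamma$-invariant.
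\end{theorem}

The proof rests on two observations. In the plane, a hole in a translation invariant gas can be moved a distance $\e$ at a cost of order $\e^2$, whatever its size. On the other hand, a periodic function which is almost convex is almost constant. Together they imply that a defect created by the substrate loses most of its dependence on the substrate once we integrate over a larger ball around it. We then iterate this over all scales.

Let us be clear about what is not proved. We obtain the absence of positional order predicted in \cite{NH}, but not the orientational order or the slow decay of correlations which would distinguish a floating solid from a fluid. We do not claim uniqueness of the Gibbs measure. Two other questions remain:
\begin{enumerate}
\item The optimal exponent. We get $\alpha=1/6000$ and have not tried to improve it. The typical gap between disks should be of order $1/\log z$, which suggests that $\alpha=1$ is the threshold.
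\item Interactions with a soft tail. Our argument uses that particles only interact by exclusion.
\end{enumerate}

Theorem \ref{t:main} is a counterpart, for spatial translations, of the theorem of J. Fr\"ohlich and T. Spencer \cite{FS} that clock models with many states and integer height functions at high temperature behave as if their symmetry were continuous. See \cite{DEG} for recent extensions. We do not use their expansion. The deformation in Lemma \ref{l:translate} is a version of Richthammer's construction \cite{R1,R2}, see also \cite{MP}, and the use of two opposite displacements goes back to \cite{FP}. The separate treatment of small and large defects is standard in renormalization group arguments \cite{BY}, and the counting in Section \ref{ss:crossing} comes from the theory of greedy lattice animals \cite{CGGK}.

In Section 2 we move the problem to the continuum and introduce gases of hard molecules. Section 3 contains the iteration and the proof of Theorem \ref{t:main}. In Section 4 we deduce Theorem \ref{t:lattice}. Two estimates on the gaps between particles are proved in the appendix.

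\section{Preliminaries}

We choose linear coordinates, by means of an Auerbach basis, such that $|x|_\infty\leq|x|\leq2|x|_\infty$. Distances and lengths refer to the norm $|\cdot|$. The ball $B_r(x)$ is closed and $B_r=B_r(0)$. The letters $C$ and $c$ denote positive universal constants, and $\tau_t$ is the translation by $t$.

An \emph{$L$-cell} is a half open square $Q$ of the grid $L\Z^2$. If $x_Q$ is its center then $Q\subset B_L(x_Q)$. An \emph{animal} is a finite set of $L$-cells which is connected when cells at distance at most $40L$ are declared adjacent. At most $e^{CN}$ animals with $N$ cells contain a given cell.

\subsection{Lifting to the continuum}\label{ss:lift}

Let $F\subset B_\e$ be a Borel fundamental domain of $\Gamma$ and $z'=\sigma(F)/\mathrm{area}(F)\leq z/2$. Take a Borel map $\psi:F\to F$ which sends $z'dx$ to $\sigma|_F$, and extend it by $\psi(x+t)=\psi(x)+t$ for $t\in\Gamma$. It maps the Poisson process of intensity $z'dx$ to the one of intensity $\sigma$, and $|\psi(x)-x|\leq2\e$. The exclusion rule becomes $\chi(x,y)=\one\{|\psi(x)-\psi(y)|\geq1\}$.

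We now divide all lengths by $1+4\e$, write $z$ for the new intensity, which is smaller than the original $z$, and rename $8\e$ as $\e$. Then
\begin{equation}\label{e:constraint}
\chi(x,y)=1\ \text{ if }|x-y|>1,\qquad \chi(x,y)=0\ \text{ if }|x-y|<1-\e.
\end{equation}
The balls of radius $\e/2$ centered on $\Gamma$ cover the plane. Since the plane is connected, $\Gamma$ is generated by $\Gamma\cap B_\e$.

We call \emph{constraint} any symmetric Borel function with values in $\{0,1\}$ which satisfies \eqref{e:constraint}, periodic or not. For finite configurations we write
\[
\int f(\w)\,d\w=\sum_{r\geq0}\frac{z^r}{r!}\int f(\{x_1,\dots,x_r\})\,dx_1\cdots dx_r,\qquad \chi(\w)=\prod_{\{x,y\}\subset\w}\chi(x,y).
\]
For a bounded Borel set $\Delta$, let $\PP_\Delta$ be the probability proportional to $\one\{\w\subset\Delta\}\chi(\w)\,d\w$.

Our parameters are chosen in the following order. First $M$ is a large even integer, then $p>0$ is small depending on $M$, and finally $\e$ is small depending on $M$ and $p$. We set
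\[
\delta=M^{-3},\quad p_k=8^{-k}p,\quad L_0=\e^{-1/1030},\quad L_k=M^kL_0,\quad \eta=(3L_0)^{-1024}.
\]
With $\alpha=1/6000$ and $\e_0$ small, the hypotheses of Theorem \ref{t:main} give
\begin{equation}\label{e:param}
\e\leq\eta L_0^{-2},\qquad z\leq\exp(L_0^{1/5}),
\end{equation}
which we assume everywhere except in Section 4.

\subsection{Gases of molecules}

A \emph{molecule} is a connected finite union of closed balls of radii at least $1/2$. Its \emph{anchor} $\langle m\rangle$ is its first point in the lexicographic order. An \emph{activity} is a measure on molecules, Borel for the Hausdorff distance, which is finite on the molecules contained in any bounded set. An activity $n$ defines a measure on finite families $\mm$ of pairwise disjoint molecules,
\[
\int f(\mm)\,d_n\mm=\sum_{r\geq0}\frac1{r!}\int_{\text{disjoint}}f(\{m_1,\dots,m_r\})\,n(dm_1)\cdots n(dm_r).
\]
We also write $\mm$ for the union of the family. For a bounded open set $\W$ let $Z_n(\W)=\int\one\{\mm\subset\W\}\,d_n\mm$. The corresponding probability is \emph{the gas of $n$ in $\W$}. In the gas of a sum of activities each molecule is labeled by its summand, and
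\begin{equation}\label{e:sum}
Z_{n+n'}(\W)=\int_{\mm\subset\W}Z_n(\W\sm\mm)\,d_{n'}\mm.
\end{equation}

Let $s_L(m)$ be the largest number of points of $m$ with mutual distances greater than $L$. Notice that $m$ is covered by $s_L(m)$ balls of radius $L$.

\begin{lemma}\label{l:size}
Every molecule satisfies $\diam m\leq Ls_L(m)$ and $s_{ML}(m)\leq1+8s_L(m)/M$.
\end{lemma}

\begin{proof}
The distances from a point of $m$ to the other points of $m$ fill an interval, which gives the first bound. For the second, take $N\geq2$ points of $m$ with mutual distances greater than $ML$. Around each of them choose points of $m$ at distances $0,2L,4L,\dots$ not exceeding $ML/4$. This shows that $s_L(m)\geq NM/8$.
\end{proof}

We measure how rare the molecules of an activity $a$ are among those of $n$ by
\[
\|a\|_{n,L}=\sup_{\W,x}\frac1{Z_n(\W)}\int_{m\subset\W,\ m\cap B_L(x)\neq\emptyset}e^{s_L(m)}Z_n(\W\sm m)\,a(dm).
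\]
This is monotone and sublinear in $a$. If $a$ is $\Gamma$-invariant, we denote by $\bar a$ the average of $\tau_ta$ over $t\in\R^2/\Gamma$.

\begin{lemma}\label{l:norm}
The following hold.
\begin{enumerate}
\item $\|a\|_{n+n',L}\leq\|a\|_{n,L}$.
\item If $n$ is invariant under all translations, then $\|\bar a\|_{n,L}\leq\|a\|_{n,L}$.
\item Given $L$-cells $Q_1,\dots,Q_r$, and integrating over disjoint $m_i\subset\W$ such that $m_i$ meets $Q_i$,
\[
\int Z_n\Big(\W\sm\bigcup_im_i\Big)\prod_{i=1}^re^{s_L(m_i)}a(dm_i)\leq\|a\|_{n,L}^r\,Z_n(\W).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), expand with \eqref{e:sum} and use the definition in each domain $\W\sm\mm$. For (2), notice that all the translates of $a$ have the same norm. For (3), integrate $m_r$ in the domain $\W\sm\bigcup_{i<r}m_i$ and continue by induction.
\end{proof}

The next Lemma is the form in which we use that periodicity and approximate convexity imply approximate invariance.

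\begin{lemma}\label{l:split}
Let $b=b_1+b_2$ with $b_1,b_2$ two $\Gamma$-invariant activities, and assume that
\begin{equation}\label{e:convex}
\tau_tb+\tau_{-t}b\geq2(1-\delta)b_1\qquad\text{for }|t|\leq\e.
\end{equation}
Then there is an activity $\nu$, invariant under all translations, such that
\[
0\leq b-\nu\leq b_2+2\bar b_2+4\delta\bar b.
\]
\end{lemma}

\begin{proof}
By periodicity \eqref{e:convex} holds for every $t$. Averaging it gives $\bar b\geq(1-\delta)b_1$, and so
\[
b\leq b_2+(1+2\delta)\bar b.
\]
Translating it gives $\tau_{2t}b+b\geq2(1-\delta)\tau_tb_1$. Since $t\mapsto2t$ preserves the Haar measure of $\R^2/\Gamma$, another average gives
\[
b\geq2(1-\delta)\bar b_1-\bar b\geq(1-2\delta)\bar b-2\bar b_2.
\]
We take as $\nu$ the positive part of the right hand side.
\end{proof}

\subsection{Near contacts}

For an $L_0$-cell $Q$ let $Q^*=B_{15L_0}(x_Q)$. We say that $Q$ is \emph{tight} if some particle in $B_{3L_0}(x_Q)$ is at distance at most $1+\eta$ from another particle. Tight cells are rare, even though $z\eta$ may be very large. The proof is left for Section \ref{ss:contacts}.

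\begin{proposition}\label{p:tight}
For any constraint and any set $Y$ of $L_0$-cells such that $Q^*\subset\Delta$ for all $Q\in Y$,
\[
\PP_\Delta(\text{all cells of $Y$ are tight})\leq p^{2\#Y}.
\]
\end{proposition}

\section{The substrate and the crystal: Case of a fine mesh}

In this section $\chi$ is the periodic constraint of Section \ref{ss:lift}. Theorem \ref{t:main} will follow from an estimate in finite volume.

\begin{theorem}\label{t:finite}
For every $r>0$ there is $R$ with the following property. If $\Delta\supset B_R$, the event $A$ only depends on $\w\cap B_r$, and $t\in\Gamma\cap B_\e$, then
\[
\PP_\Delta(\tau_tA)+\PP_\Delta(\tau_{-t}A)\geq\PP_\Delta(A)-\tfrac12.
\]
\end{theorem}

\subsection{Reduction to an invariant gas}

For each $k\geq0$ we will cover the particles by a random family of disjoint molecules, called of \emph{level $k$}. Each molecule is either \emph{neutral} or \emph{active}. A \emph{filled} molecule is a molecule together with the particles that it contains. The construction will be such that, when $\w$ has the weight $\chi(\w)d\w$, the family of filled molecules has the weight
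\begin{equation}\label{e:rep}
d_{\hat n_k+\hat a_k}\mm.
\end{equation}
Here $\hat n_k$ and $\hat a_k$ are $\Gamma$-invariant measures on neutral and active filled molecules respectively. Forgetting the particles turns them into activities $n_k$ and $a_k$. We say that $(H_k)$ holds if we have \eqref{e:rep} and moreover:
\begin{enumerate}
\item[(a)] $n_k=\nu_0+\dots+\nu_k$, where $\nu_j$ is invariant under \emph{all} translations and its molecules, called of type $j$, have diameter at most $10L_j$. The activity $\nu_0$ is the image of $z\,dx$ by $x\mapsto B_{1/2}(x)$.
\item[(b)] $\|\nu_j\|_{n_j,L_j}\leq8^{-j}\sqrt p$ for $1\leq j\leq k$.
\item[(c)] $\|a_k\|_{n_k,L_k}\leq p_k$.
\end{enumerate}
The particles inside of a neutral molecule still see the substrate. Only their total weight does not.

The neutral gas leaves some free space along every curve, uniformly in $k$. This is the content of the next Lemma, proved in Section \ref{ss:crossing}.

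\begin{lemma}\label{l:crossing}
Assume $(H_k)$ and let $L'=L_{k+1}$. If $\W\supset B_{3L'}(y)\sm B_{L'}(y)$, then the gas of $n_k$ in $\W$ has the following property with probability at least $1-\delta/2$. Every polygonal curve which crosses the annulus $\{3L'/2\leq|x-y|\leq5L'/2\}$ has length at least $\ell=c\eta L'/L_0$ outside of the molecules.
\end{lemma}

We use this space in order to move a hole.

\begin{lemma}\label{l:translate}
Assume $(H_k)$ and let $L'=L_{k+1}$. If $\W\supset B_{3L'}(y)$, the set $S\subset B_{L'}(y)$ is compact and nonempty, and $|t|\leq\e$, then
\[
Z_{n_k}(\W\sm(S+t))+Z_{n_k}(\W\sm(S-t))\geq2(1-\delta)Z_{n_k}(\W\sm S).
\]
\end{lemma}

\begin{proof}
As $n_k$ is translation invariant, it is the product of the Lebesgue measure for the anchor and a measure for the shape. We fix the number $N$ of molecules and their shapes. Their anchors $X=(x_1,\dots,x_N)$ vary in the open set where $m_1,\dots,m_N$ and $m_0=S$ are pairwise disjoint. Let
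\[
\rho(x)=\min\big\{\dist(m_0,m_{i_1})+\dist(m_{i_1},m_{i_2})+\dots+\dist(m_{i_r},x)\big\},
\]
the minimum being over all chains of distinct molecules starting at $m_0$, with $r\geq0$. This function is $1$-Lipschitz. On $m_i$ it takes a constant value $\rho_i$, which is the minimum over the chains ending at $m_i$, and $\rho_0=0$. The earlier members of an optimal chain for $m_i$ have strictly smaller values of $\rho$.

By \eqref{e:param} we have $\e/\ell<1$. Hence
\[
\Phi_\pm(x)=x\pm t\,(1-\rho(x)/\ell)^+
\]
are homeomorphisms of the plane. They translate $S$ by $\pm t$, and $m_i$ by $\pm t\varphi_i$ where $\varphi_i=(1-\rho_i/\ell)^+$. Let $T_\pm(X)=(x_i\pm t\varphi_i)_{i=1}^N$, which are Lipschitz functions of $X$.

Let $E$ be the set of $X$ such that the molecules are in $\W\sm S$ and $\rho\geq\ell$ outside of $B_{5L'/2}(y)$. Molecules are polygonally connected, so by Lemma \ref{l:crossing} this event has probability at least $1-\delta/2$ for the gas in $\W\sm S$. For $X\in E$ the map $\Phi_\pm$ is the identity outside of $\W$. Therefore $T_\pm(X)$ is a disjoint family in $\W\sm(S\pm t)$.

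\emph{The maps $T_\pm$ are injective.} If $X$ and $X'$ have the same image, then $|x_i-x_i'|\leq(\e/\ell)|\rho_i-\rho_i'|$ for all $i$. Suppose that $\rho_i\neq\rho_i'$ for some $i$. Choose such an index with $\min(\rho_i,\rho_i')$ minimal, say with $\rho_i<\rho_i'$, and let $m_j$ precede $m_i$ in an optimal chain for $X$. Then $\rho_j<\rho_i$, so $\rho_j=\rho_j'$ and $m_j=m_j'$. We reach the contradiction
\[
\rho_i'\leq\rho_j+\dist(m_j,m_i')\leq\rho_i+|x_i-x_i'|<\rho_i'.
\]

\emph{The Jacobians.} Near a given $X$ only the chains which are optimal at $X$ matter. Thus $\varphi_i$ depends locally only on $x_i$ and on the $x_j$ with $\rho_j<\rho_i$. Ordering the molecules by $\rho$ makes $DT_\pm$ block triangular, and for almost every $X$,
\[
J_\pm=\det DT_\pm=\prod_i(1\pm\beta_i),\qquad\beta_i=t\cdot\nabla_{x_i}\varphi_i.
\]
As $\rho_i$ is $1$-Lipschitz in $x_i$ we have $|\beta_i|\leq\e/\ell$. If $\rho_i\geq\ell$ then $\varphi_i$ is at its minimum and $\beta_i=0$. On $E$ the remaining molecules are inside of $B_{5L'/2}(y)$, and there are at most $25L'^2$ of them. By \eqref{e:param},
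\[
J_++J_-\geq2\Big(\prod_i(1-\beta_i^2)\Big)^{1/2}\geq2\Big(1-\frac{25L'^2\e^2}{\ell^2}\Big)\geq2(1-CL_0^{-2})\geq2(1-\delta/2).
\]
By the area formula, the Lebesgue measures of $T_+(E)$ and $T_-(E)$ add up to at least $2(1-\delta/2)$ times that of $E$. We conclude by integrating over the shapes and summing over $N$.
\end{proof}

\subsection{Initial step}

We say that a particle \emph{overlaps} if it is at distance at most $1$ from another one. Replace every overlapping particle $x$ by $B_{17L_0}(x)$ and every other particle by $B_{1/2}(x)$. The molecules of level $0$ are the connected components of the union. A component is neutral if it is a single ball of radius $1/2$, and it is active otherwise. Two small balls never touch, so an active molecule contains a large ball.

Particles in different components are at distance greater than $1$. Hence $\chi(\w)$ factorizes over the components, and each component is determined by its own particles. Conversely, any pairwise disjoint components can be put together. This gives \eqref{e:rep} with $n_0=\nu_0$.

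\begin{lemma}\label{l:initial}
$(H_0)$ holds.
\end{lemma}

\begin{proof}
We have to check (c). Fix $\W$ and $x$, and let $\Delta=\{v:B_{1/2}(v)\subset\W\}$. The integral in the definition of $\|a_0\|_{n_0,L_0}$ runs over the configurations in $\Delta$ with exactly one active molecule $m$, where $m\subset\W$ meets $B_{L_0}(x)$. Let $Y$ be the set of $L_0$-cells containing an overlapping particle. Then $Y$ is an animal within distance $CL_0$ of $x$, we have $s_{L_0}(m)\leq C\#Y$, and $Q^*\subset\Delta$ for all $Q\in Y$.

Define the constraint $\chi_Y(v,v')$ to be $\chi(v,v')$ if both points are in cells of $Y$, and $\one\{|v-v'|>1\}$ otherwise. Let $\Xi(Y)=\int_{\w\subset\Delta}\chi_Y(\w)d\w$, so that $\Xi(\emptyset)=Z_{n_0}(\W)$. A configuration allowed by $\chi_Y$ in which $Q$ is not tight is allowed by $\chi_{Y\sm\{Q\}}$. Proposition \ref{p:tight} then gives $\Xi(Y\sm\{Q\})\geq\Xi(Y)/2$, and by induction $\Xi(Y)\leq2^{\#Y}\Xi(\emptyset)$.

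The configurations which produce $Y$ are allowed by $\chi_Y$ and make all the cells of $Y$ tight. By the same Proposition their weight is at most $(2p^2)^{\#Y}\Xi(\emptyset)$. Therefore
\[
\|a_0\|_{n_0,L_0}\leq\sum_{N\geq1}e^{CN}(2p^2)^N\leq p.\qedhere
\]
\end{proof}

\subsection{Inductive step}

Assume $(H_k)$ and write $n=n_k$, $a=a_k$, $L=L_k$ and $L'=L_{k+1}$. For each active molecule $m$ we choose independently a uniform point $y\in B_{L'/2}(\langle m\rangle)$ and draw the ball $B_{4L'}(y)$. The molecules of level $k+1$ are the connected components of the union of these balls with all the molecules of level $k$.

A component without new balls is an old neutral molecule, and it stays neutral. The other components are called \emph{clusters}. A family of active molecules is \emph{simple} if it consists of a single molecule of diameter at most $L'/2$, and a cluster is simple if its active molecules form a simple family.

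The weight \eqref{e:rep} and the law of the centers are products, and two components are compatible exactly when they are disjoint. Grouping by components, we see that the new family has again a weight of the form \eqref{e:rep}. Its activity is $n+b+b^*$, where $b$ and $b^*$ are the images of the weights of the simple and the non simple clusters by the map which takes the union. Both are $\Gamma$-invariant.

For a nonempty family $\mm$ of active molecules let $U(\mm)=\mm+B_{5L'}$. We say that $\mm$ is \emph{linked} if $U(\mm)$ is connected. Every neutral molecule in a cluster meets one of the new balls and has diameter at most $10L\leq L'/2$. Hence a cluster $K$ with active family $\mm$ satisfies $K\subset U(\mm)$, and $\mm$ is linked.

\begin{lemma}\label{l:linked}
Let $n'$ be $n$ or $n+a$. Given $\W$ and $x$, let $\mathcal L$ be the set of linked, non simple families $\mm\subset\W$ such that $U(\mm)$ meets $B_{L'}(x)$. Then
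\[
\int_{\mathcal L}e^{s_{L'}(U(\mm))}Z_{n'}(\W\sm\mm)\,d_a\mm\leq\frac{p_k}{16}Z_{n'}(\W).
\]
\end{lemma}

\begin{proof}
Let $\mm=\{m_1,\dots,m_r\}$ and $h=\sum_is_L(m_i)$. Let $Y$ be the animal of $L'$-cells which meet $U=U(\mm)$, and $N=\#Y$. For a universal $C_1$, there are at most $e^{C_1N}$ choices of $Y$ and $s_{L'}(U)\leq C_1N$. By Lemma \ref{l:size}, $N\leq C\sum_is_{L'}(m_i)\leq C(r+h/M)$. For $M$ large this gives
\[
e^{s_{L'}(U)}\leq e^{-(C_1+2)N}e^{(2C_1+2)N}\leq e^{-(C_1+2)N}C^re^{h/2}.
\]
If $r=1$ then $h\geq M/2$, because the family is not simple, and so $e^{h/2}\leq e^{-M/4}e^h$.

Each $m_i$ meets one of the $M^2N$ cells of side $L$ inside of $Y$. We apply parts (1) and (3) of Lemma \ref{l:norm} for each fixed $Y$. With $u=CM^2p_k\leq1$, the integral divided by $Z_{n'}(\W)$ is at most
\[
\sum_{N\geq1}e^{-2N}\Big(e^{-M/4}uN+\sum_{r\geq2}\frac{(uN)^r}{r!}\Big)\leq C\big(M^2e^{-M/4}+M^4p\big)p_k\leq\frac{p_k}{16}.\qedhere
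\]
\end{proof}

Simple clusters gain nothing from this count. For them we use the translation of the hole.

\begin{lemma}\label{l:inductive}
The clusters can be labeled as neutral or active in such a way that $(H_{k+1})$ holds.
\end{lemma}

\begin{proof}
Fix the active family $\mm$ of a cluster $K\subset\W$ and the centers of its balls. The neutral molecules of $K$, together with a neutral family in $\W\sm K$, form a neutral family in $\W\sm\mm$. We recover the former as those members which meet the balls. Hence the integral of $Z_n(\W\sm K)$ over the neutral molecules of $K$ is at most $Z_n(\W\sm\mm)$. Lemma \ref{l:linked} now gives
\begin{equation}\label{e:large}
\|b^*\|_{n,L'}\leq p_k/16.
\end{equation}

A simple cluster has diameter at most $8L'+20L\leq10L'$. Let $b=b_1+b_2$, where $b_1$ is the contribution of the centers with $|y-\langle m\rangle|\leq L'/2-\e$. The other centers have probability at most $4\e/L'\leq\delta$. If a simple cluster $K$ meets $B_{L'}(x)$ then $s_{L'}(K)\leq C$ and its active molecule is in $B_{11L'}(x)$, which is covered by $CM^2$ cells of side $L$. By the previous paragraph,
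\begin{equation}\label{e:small}
\|b\|_{n,L'}\leq CM^2p_k,\qquad\|b_2\|_{n,L'}\leq C\delta M^2p_k.
\end{equation}

We now verify \eqref{e:convex}. In a simple cluster $m\subset B_{L'}(y)$. Let $\mm$ now denote the family of its neutral molecules which meet $\partial B_{4L'}(y)$. As a set, the cluster is $B_{4L'}(y)\cup\mm$. Its other neutral molecules form an arbitrary family in $\W_{y,\mm}\sm m$, where
\[
\W_{y,\mm}=\operatorname{int}B_{4L'}(y)\sm\mm\supset B_{3L'}(y).
\]
Therefore, for every $f\geq0$,
\begin{align*}
\int f\,db&=\frac1{\mathrm{area}(B_{L'/2})}\int dy\int f(B_{4L'}(y)\cup\mm)\,I_0(y,\mm)\,d_n\mm,\\
I_t(y,\mm)&=\int_{\diam m\leq L'/2,\ |\langle m\rangle+t-y|\leq L'/2}Z_n(\W_{y,\mm}\sm(m+t))\,a(dm),
\end{align*}
where all the members of $\mm$ meet $\partial B_{4L'}(y)$. Since $dy$ and $n$ are translation invariant, $\tau_tb$ is given by the same formula with $I_t$ instead of $I_0$. For $|t|\leq\e$ we restrict $I_t$ and $I_{-t}$ to $|\langle m\rangle-y|\leq L'/2-\e$ and apply Lemma \ref{l:translate} with $S=m$. The result is exactly \eqref{e:convex}.

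Let $\nu_{k+1}$ be the activity given by Lemma \ref{l:split}. We declare a simple cluster $K$ to be neutral, independently of everything else, with probability $(d\nu_{k+1}/db)(K)$, using a $\Gamma$-invariant version of the derivative. All the other clusters are active. Then \eqref{e:rep} holds with
\[
n_{k+1}=n+\nu_{k+1},\qquad a_{k+1}=b^*+(b-\nu_{k+1}),
\]
and (a) is clear. By Lemmas \ref{l:norm} and \ref{l:split}, \eqref{e:large} and \eqref{e:small},
\begin{align*}
\|\nu_{k+1}\|_{n_{k+1},L'}&\leq CM^2p_k\leq8^{-k-1}\sqrt p,\\
\|a_{k+1}\|_{n_{k+1},L'}&\leq\frac{p_k}{16}+C\delta M^2p_k\leq\frac{p_k}8.\qedhere
\end{align*}
\end{proof}

\subsection{Proof of Theorems \ref{t:finite} and \ref{t:main}}

By Lemmas \ref{l:initial} and \ref{l:inductive}, $(H_k)$ holds for every $k$.

\begin{proof}[Proof of Theorem \ref{t:finite}]
Fix $k$ with $L_k\geq r$. Let $R=5L_{k+1}$ and let $O$ be the interior of $B_R$. We apply the construction to a sample of $\PP_\Delta$. This amounts to restricting \eqref{e:rep} to families whose particles are in $\Delta$, and normalizing. Call a molecule \emph{inner} if it is contained in $O$ and \emph{outer} otherwise. The restriction is void for inner molecules. So, given the outer filled molecules of level $j$, the inner ones form the gas of $n_j+a_j$ in the part of $O$ that is left free.

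We first show that the outer molecules stay away from the center. For $0\leq j\leq k$ set
\[
d_j=2^{j-k-1}L_{k+1}=(M/2)^{k+1-j}L_j,\qquad r_j=R-d_0-\dots-d_j>4L_{k+1}.
\]
Let $E_j$ be the event that no outer molecule of level $j$ meets $B_{r_j}$.

If $E_0$ fails, there is a chain of overlapping particles in $B_{R-17L_0}$, with steps at most $35L_0$, which covers a distance $d_0-CL_0\geq d_0/2$. It gives an animal of $N=\lceil cd_0/L_0\rceil$ tight cells with $Q^*\subset\Delta$. By Proposition \ref{p:tight},
\[
\PP_\Delta(E_0^c)\leq CM^{2(k+1)}(Cp^2)^N\leq CM^{2(k+1)}e^{-(M/2)^{k+1}}.
\]

Suppose that $E_j$ holds and $E_{j+1}$ fails, and let $L'=L_{j+1}$. Then some cluster meets both $B_{r_{j+1}}$ and the complement of $O$. It is covered by the sets $m+B_{5L'}$, with $m$ among its active molecules, and those with $m$ outer do not meet $B_{r_j-5L'}$. Hence there is a linked family $\mm$ of inner active molecules with $\diam U(\mm)\geq d_{j+1}-5L'>11L'$. It is not simple, and $s_{L'}(U(\mm))\geq(M/2)^{k-j}-5$. Lemma \ref{l:linked}, with $n'=n_j+a_j$, bounds the expected number of such subfamilies. Covering $O$ by $CM^{2(k-j)}$ balls of radius $L'$ we get
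\[
\PP_\Delta(E_j\sm E_{j+1})\leq CM^{2(k-j)}e^{-(M/2)^{k-j}}.
\]
Altogether $\PP_\Delta(E_k^c)\leq C\sum_{i\geq1}M^{2i}e^{-(M/2)^i}\leq1/4$ for $M$ large.

By (c) and Lemma \ref{l:norm}(1), there is an inner active molecule of level $k$ with probability at most $CM^2p\leq1/4$. Let $G$ be the event that $E_k$ holds and all the inner molecules of level $k$ are neutral. We have shown that $\PP_\Delta(G)\geq1/2$.

On $G$ we divide the molecules of level $k$ into the outer family $\mm'$, the family $\mm$ of those which meet $B_r$, and the rest. The event $A$ is determined by the particles of $\mm$. Let $\W=O\sm\mm'\supset B_{4L_{k+1}}$ and $S=B_r\cup\mm\subset B_{11L_k}$. If $\Xi$ is the normalization of $\PP_\Delta$, then for $v\in\{0,t,-t\}$,
\[
\Xi\;\PP_\Delta(\tau_vA\cap G)=\iint\one_A(\mm)\,Z_{n_k}(\W\sm(S+v))\,d_{\hat n_k}\mm\;d_{\hat n_k+\hat a_k}\mm'.
\]
Here $\mm'$ runs over the outer families which avoid $B_{r_k}$ and have their particles in $\Delta$, and $\mm$ over the families all of whose members meet $B_r$. For $v\neq0$ the formula is obtained by making the same division with $B_r+v$ and using that $\hat n_k$ is $\Gamma$-invariant. Lemma \ref{l:translate} now gives
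\[
\PP_\Delta(\tau_tA)+\PP_\Delta(\tau_{-t}A)\geq2(1-\delta)\PP_\Delta(A\cap G)\geq\PP_\Delta(A)-\tfrac12.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Every Gibbs measure is a mixture of extremal ones, and distinct extremal Gibbs measures are mutually singular \cite[Theorems 7.26 and 7.7]{Ge}. These results apply by viewing a configuration as a field indexed by the translates of $F$. It is then enough to consider an extremal $\mu$.

Let $\Lambda$ be a finite union of translates of $F$ which contains $B_{R+2}$. Given the configuration outside of $\Lambda$, the one inside is the image by $\psi$ of a sample of $\PP_\Delta$, where $\Delta\supset B_R$ is the set of $x\in\Lambda$ such that $\psi(x)$ is compatible with the exterior particles. The map $\psi$ commutes with $\Gamma$ and pulls back local events to local events. By Theorem \ref{t:finite}, for every local event $A$ and every $t\in\Gamma\cap B_\e$,
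\[
\mu(\tau_tA)+\mu(\tau_{-t}A)\geq\mu(A)-\tfrac12.
\]
The measures $\tau_{\pm t}\mu$ are extremal Gibbs measures. If they were different from $\mu$, then $\mu$ would be singular to their sum. By approximation there would be a local $A$ with $\mu(A)>3/4$ and $\mu(\tau_tA)+\mu(\tau_{-t}A)<1/4$, a contradiction. Thus $\mu$ is invariant under $\Gamma\cap B_\e$, which generates $\Gamma$.
\end{proof}

\section{The substrate and the crystal: Case of the lattice gas}

In this section we prove Theorem \ref{t:lattice} with $\gamma=\alpha/2$. We return to the notation of the introduction, and constants may depend on the norm.

\subsection{The fugacity}

After dividing lengths by $D$, the model \eqref{e:model} corresponds to $\Gamma=D^{-1}\Z^2$ and to $\lambda$ times its counting measure. The mesh is $\e\leq C/D$ and the mean activity is $z\leq C\lambda D^2$. If $\lambda\leq\exp(D^\gamma)$ and $D$ is large, then $z\leq\exp(\e^{-\alpha})$, and the first part follows from Theorem \ref{t:main}.

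\begin{remark}
In this range every extremal Gibbs measure is translation invariant and tail trivial, hence mixing. So there is no sublattice order, no columnar order and no quasiperiodic order. The same proof applies to the triangular and honeycomb lattices.
\end{remark}

\subsection{The density}

Suppose that $\mu$ is not translation invariant, so that $\lambda>\exp(D^\gamma)$. Let $\Lambda=[-l,l]^2$ in the rescaled plane, with area $|\Lambda|$. Dilate a densest packing by $1+2\e$ and move each point to a nearest point of $\Gamma$. For $l$ large, this gives a configuration in $\Lambda$ with at least $(1-5\e)\rho_*|\Lambda|$ points which is compatible with every boundary condition.

On the other hand $\Lambda$ is covered by $C|\Lambda|$ sets of diameter less than one. Each has at most $CD^2$ sites and at most one particle, so there are at most $D^{C|\Lambda|}$ configurations. For $D$ large we obtain
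\[
\mu\Big(\#(\w\cap\Lambda)<(1-D^{-\gamma/2})\rho_*|\Lambda|\Big)\leq D^{C|\Lambda|}\lambda^{-(D^{-\gamma/2}-5\e)\rho_*|\Lambda|}\leq e^{-|\Lambda|}.
\]
The Borel--Cantelli lemma gives the second part of Theorem \ref{t:lattice}.

\section{Appendix}

\subsection{Near contacts}\label{ss:contacts}

To show that small gaps are unlikely we remove the particles which are almost in contact along a circle, and dilate the configuration inside of it. This improves the bound on the number of near contacts, so that on a second circle there are fewer particles to remove. After three rounds there are none.

\begin{lemma}\label{l:contacts}
Let $R$ be sufficiently large, $z\leq\exp(R^{1/5})$ and $\e\leq R^{-1024}$. For any constraint and any $\Delta\supset B_{4R+1}$, the $\PP_\Delta$-probability that some particle in $B_R$ is at distance at most $1+R^{-1024}$ from another particle is at most $3/R$.
\end{lemma}

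\begin{proof}
Let $\eta_0=R^{-2}$ and $\eta_{i+1}=\eta_i^8$, so that $\eta_3=R^{-1024}$. A particle is \emph{$i$-close} if there is another one at distance at most $1+\eta_i$. Let $T_i$ be the number of $i$-close particles in $B_{(4-i)R}$. The ball $B_{4R+1}$ holds at most $t_0=CR^2$ particles, so $T_0\leq t_0$. Define
\[
v_i=\lfloor12t_i/R\rfloor,\qquad N_i=1+v_i\lceil R^{1/4}\rceil,\qquad t_{i+1}=2N_i-2\leq48R^{-3/4}t_i.
\]
Then $t_3\leq CR^{-1/4}<1$, and it suffices to show that for $i=0,1,2$,
\begin{equation}\label{e:round}
\PP_\Delta(T_i\leq t_i,\ T_{i+1}>t_{i+1})\leq1/R.
\end{equation}
Fix $i$, write $N=N_i$, and let $\w$ be in this event.

\emph{Choice of a circle.} Consider the radii $r\in\eta_i\Z\cap[(3-i)R+4,(4-i)R]$. Their number is between $R/(2\eta_i)$ and $R/\eta_i$. For all but $CR^2$ of them, and hence for at least $R/(4\eta_i)$ of them, $B_{r+\eta_i}\sm B_r$ contains no particle. A given particle is in $B_r\sm B_{r-2}$ for at most $3/\eta_i$ radii. So we can choose $r$ such that $B_{r+\eta_i}\sm B_r$ is empty and the set $V$ of $i$-close particles in $B_r\sm B_{r-2}$ has at most $v_i$ elements.

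\emph{Choice of particles.} Join the particles at distance at most $1+\eta_{i+1}$, and color a spanning forest of this graph properly with two colors. Since $T_{i+1}\geq2N-1$, there is a set $X\subset B_{r-4}$ of $N$ non isolated particles with the same color. Write
\[
\w=\w_{\rm out}\cup\w_{\rm in}\cup V\cup X,\qquad\w_{\rm out}=\w\sm B_r,
\]
as a disjoint union. Every point of $X$ is at a distance in $[1-\e,1+\eta_{i+1}]$ from a point of $\w_{\rm in}$.

Now fix $r$. Let $f(\w_{\rm out},\w_{\rm in})$ be the $dV\,dX$ measure of the pairs $(V,X)$ for which the union is an allowed configuration in $\Delta$ with all the properties above. The set $V$ lies in a region of area $CR$, and $X$ in a region of area $CR^2\eta_{i+1}$. Thus
\[
f\leq(1+CzR)^{v_i}(CzR^2\eta_{i+1})^N.
\]

\emph{Dilation.} Suppose that $f(\w_{\rm out},\w_{\rm in})>0$ and take one such pair $(V,X)$. Delete $V$ and dilate $\w_{\rm in}\cup X$ by $1+s$, with $s=\eta_i/(16R)$. Each point moves by at most $\eta_i/4$. The dilated points are at mutual distances at least $(1-\e)(1+s)\geq1+s/2$. Their distance to $\w_{\rm out}$ is at least $1+3\eta_i/4$, because each of them was either in $B_{r-2}$ or not $i$-close. So the $N$ points of $(1+s)X$ can be moved freely by up to $s/5$, and all of these distances remain greater than $1$.

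Let $g(\w_{\rm out},\w')$ be the $dX'$ measure of the sets $X'$ of $N$ points such that
\[
\w'\cup X'\subset B_{r+\eta_i},\qquad\w_{\rm out}\subset\Delta\sm B_{r+\eta_i},\qquad\chi(\w_{\rm out}\cup\w'\cup X')=1.
\]
We have shown that $g(\w_{\rm out},(1+s)\w_{\rm in})\geq(czs^2)^N$ whenever $f>0$. The dilation has Jacobian at least one, and a configuration can be written as $\w_{\rm out}\cup\w'\cup X'$ in at most $(CR^2)^N$ ways. Therefore
\[
\iint g(\w_{\rm out},(1+s)\w_{\rm in})\,d\w_{\rm out}\,d\w_{\rm in}\leq(CR^2)^N\int_{\w\subset\Delta}\chi(\w)\,d\w.
\]
It follows that the contribution of the radius $r$ to \eqref{e:round} is at most
\[
(1+CzR)^{v_i}\big(CR^4\eta_{i+1}s^{-2}\big)^N\leq e^{v_iR^{1/4}}\big(CR^6\eta_i^6\big)^N\leq e^{v_iR^{1/4}}\eta_i^{2N}\leq\eta_i^2.
\]
The sum over $r$ is at most $R\eta_i\leq1/R$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:tight}]
Given the particles outside of $Q^*$, those inside have law $\PP_{\Delta'}$ with $\Delta'\supset B_{15L_0-1}(x_Q)$. By \eqref{e:param} and Lemma \ref{l:contacts} with $R=3L_0$, the conditional probability that $Q$ is tight is at most $1/L_0$. This event only depends on the particles in $Q^*$. Some residue class of cells modulo $31$ contains at least $\#Y/961$ cells of $Y$, and their balls $Q^*$ are disjoint. The probability is then at most $L_0^{-\#Y/961}\leq p^{2\#Y}$.
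\end{proof}

\subsection{Crossing an annulus}\label{ss:crossing}

\begin{proof}[Proof of Lemma \ref{l:crossing}]
For $1\leq j\leq k$, an $L_j$-cell is \emph{$j$-bad} if it contains the anchor of a molecule of type $j$. An $L_0$-cell $Q$ is \emph{$0$-bad} if the ball $B_{16L_0}(x_Q)$ is contained in $\W$ and meets no molecule of positive type, and $Q$ is tight for the centers of the molecules of type $0$. For any $N$ distinct $L_j$-cells,
\begin{equation}\label{e:bad}
\PP(\text{all of them are $j$-bad})\leq(8^{-j}\sqrt p)^N.
\end{equation}
For $j\geq1$ this follows from (b) and Lemma \ref{l:norm}. For $j=0$ we condition on the molecules of positive type and use Proposition \ref{p:tight} with the constraint $\one\{|x-x'|>1\}$.

The \emph{$j$-obstacle} of a $j$-bad cell is the concentric square of side $61L_j$, seen as a set of $L_0$-cells. An $L_0$-cell is \emph{free} if it is in no obstacle. Consider a curve which crosses the annulus. We may assume that it stays in it.

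Suppose that the curve meets a free cell $Q$. Then $B_{16L_0}(x_Q)\subset\W$, and by the bound on the diameters in (a) this ball meets no molecule of positive type. As $Q$ is not $0$-bad, it is not tight. The curve has an arc of diameter at least $L_0$ inside of $B_{2L_0}(x_Q)$. The molecules met by this arc are balls of diameter one at mutual distances greater than $\eta$, so the arc has length at least $\eta$ outside of them. The balls $B_{2L_0}(x_Q)$ have bounded overlap. It is then enough to show that, with probability at least $1-\delta/2$, every crossing curve meets at least $L'/(4L_0)$ free cells.

A \emph{path} is a sequence of $L_0$-cells, consecutive ones having intersecting closures, from a cell meeting the inner circle to a cell meeting the outer circle. Its \emph{cost} is the number of free terms. The cells met by a crossing curve contain a self avoiding path. Take a path of least cost, and among those a shortest one. It has at most $61L_j/L_0$ terms in any $j$-obstacle, since otherwise we could shorten it inside of that obstacle at no cost.

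This path has at least $L'/(2L_0)$ terms. Let $N_j$ be the number of $j$-obstacles met by the first $L'/(2L_0)$ of them. If the cost is less than $L'/(4L_0)$ then $\sum_j61N_jL_j>L'/4$. Hence for some $j$,
\[
N_j\geq N:=\lceil u_jL'/L_j\rceil,\qquad u_j=2^{-j}/500.
\]
List $N$ of the corresponding bad cells in the order in which their obstacles are first visited. Let $w_1,\dots,w_N\in\Z^2$ be their indices in the grid of side $L_j$, and $w_0$ the index of the cell of $y$. Then
\[
\sum_{i=1}^N|w_i-w_{i-1}|_\infty\leq C(L'/L_j+N)\leq CN/u_j.
\]
The number of such sequences is at most
\[
e^{CN}\Big(\sum_{w\in\Z^2}e^{-u_j|w|_\infty}\Big)^N\leq(C4^j)^N.
\]
By \eqref{e:bad}, the probability that one of them consists of distinct $j$-bad cells is at most $(C2^{-j}\sqrt p)^N\leq C2^{-j}\sqrt p$. The sum over $j$ is at most $C\sqrt p\leq\delta/2$.
\end{proof}

\end{document}
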